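\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}

\title{A uniform bound for $R$-equivalence\\ over henselian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a henselian discretely valued field with separably closed residue field. Let $X\subset\PP^n_K$ be a smooth separably rationally connected variety of degree at most $d$, with arbitrary reduction. We show that there is an integer $e=e(n,d)$ such that, if the residue characteristic is zero or larger than $e$, any two rational points of $X$ are joined by a very free curve over $K$ of degree at most $e$. In particular, $R$-equivalence is trivial on all smooth Fano varieties of a given dimension over $\CC((t))$, and over $\QQ_p^{\rm nr}$ for all but finitely many $p$.
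\end{abstract}

\section{Introduction}

Two rational points of a projective variety $X$ over a field $K$ are \emph{$R$-equivalent} if a finite chain of $K$-morphisms $\PP^1_K\to X$ leads from one to the other. We write $X(K)/R$ for the set of classes, and $A_0(X)$ for the Chow group of zero-cycles of degree zero. One expects both to be small when $X$ has many rational curves.

\begin{df}
A \emph{very free curve} on a smooth variety $V$ is a morphism $f:\PP^1\to V$ with $f^*T_V$ ample. It \emph{joins} $f(0)$ to $f(\infty)$. A smooth projective geometrically integral variety is \emph{separably rationally connected} if it has a very free curve over an algebraic closure. In characteristic zero one simply says \emph{rationally connected}.
\end{df}

Colliot-Th\'el\`ene \cite[10.11, 11.3]{CT} asked whether $X(K)/R$ and $A_0(X)$ are trivial for such varieties when $K$ is $\CC((t))$ or the function field of a complex curve. Pirutka \cite{Pi} proved this for rationally simply connected varieties. By \cite{dJS}, her result applies to smooth complete intersections in $\PP^n$ with $\sum d_i^2\le n+1$. She finds a rational point in every fibre of an evaluation map, so her chains have bounded degree.

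Over $\CC((t))$, $R$-equivalence is also known to be trivial in the case of good reduction \cite{Ko04}, and for quartic del Pezzo surfaces and certain cubic surfaces \cite{Ti15}. Hu and Wu \cite[Cor.~1.4]{HW}, using \cite{Ti20}, recently proved that $A_0(X)=0$ for all rationally connected varieties over this field. Over $\QQ_p^{\rm nr}$, Duesler and Knecht \cite{DK} showed that rational points exist once $p$ is large in terms of the Hilbert polynomial.

We remove rational simple connectedness from the local case of Pirutka's theorem for smooth varieties, while keeping a bound on the degree. We also allow any sufficiently large residue characteristic.

\begin{theo}\label{main}
For all $n,d$ there is an integer $e$ with the following property. Let $K$ be a henselian discretely valued field whose residue characteristic is zero or larger than $e$. Let $X\subset\PP^n_K$ be a smooth separably rationally connected variety of degree at most $d$.
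\begin{itemize}
\item[(i)] Any two points of $X(K)$ are joined by a very free curve of degree at most $e$, defined over an unramified extension of degree at most $e$.
\item[(ii)] If the residue field is separably closed, then $X(K)/R$ has exactly one element and $A_0(X)=0$.
\end{itemize}
\end{theo}

\begin{cor}\label{fano}
For every $n$ there is an integer $e$ such that, for $K$ as above, (i) and (ii) hold for all smooth complete intersections in $\PP^n_K$ with $\sum d_i\le n$. If $K$ has characteristic zero, for instance $K=\QQ_p^{\rm nr}$ with $p>e$, they hold for all smooth Fano varieties of dimension $n$.
\end{cor}

The case of a single variety over $\CC((t))$ is one step of the proof (Proposition \ref{laurent}). It gives no bound on the degree, so it does not transfer to positive residue characteristic. For that we need valuations of higher rank. Recall that a \emph{$\ZZ$-group} is an ordered abelian group with a convex subgroup $\ZZ$ and divisible quotient.

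\begin{theo}\label{higher}
Let $K$ be a henselian valued field whose value group is a $\ZZ$-group and whose residue field is algebraically closed of characteristic zero. Then every smooth projective rationally connected $K$-variety has exactly one $R$-equivalence class.
\end{theo}

We do not settle small residue characteristics, and $e$ is not effective. Over the function field of a complex curve we obtain the result only at each place. The global statement would imply that all conic bundles over $\PP^2_\CC$ are unirational.

In Section \ref{s2} we glue analytic maps by means of very free curves. This is a non-archimedean analogue of the grafting of \cite{Go} and \cite{HW}; compare also \cite{XX}. In Section \ref{s3} we show that the vanishing cycles of a degeneration bound trees of rational curves. Lemma \ref{bend} there is a relative variant of the logarithmic bend-and-break of Chen and Tseng (see the account in \cite{Xu26}). Section \ref{s4} lifts $R$-equivalence from the special fibre. The theorems are proved in Section \ref{s5}. There the degeneration of covers follows \cite{GHS,TZ}, and the use of the minimal model program follows \cite{HX,dFKX,Ti20}; see also \cite{Bu}. Section \ref{s6} contains the proof of the corollary.

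\section{Rational curves over complete fields}\label{s2}

Until \S\ref{bound}, all fields and residue fields have characteristic zero.

\subsection{Very free curves}

We use three standard facts.

\medskip\noindent
(V1) The very free curves on a smooth irreducible variety $V$ form a scheme $W$, and evaluation at $0,\infty$ is a smooth morphism $W\to V\times V$. The same holds in smooth families. Over an algebraically closed field these curves sweep out an open set, any two points of which are joined by one of them. This set is $V$ if $V$ is projective and rationally connected \cite[II.3.5, IV.3.9]{Ko96}.

\medskip\noindent
(V2) Let $X$ be smooth, projective and rationally connected over a field with a nontrivial henselian valuation. Then $R$-equivalent points are joined by a very free curve over that field \cite[Thm.~23]{Ko04}. In rank one, the points of a smooth variety are dense in its points over the completion. Hence $R$-equivalence can be tested over the completion.

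\medskip\noindent
(V3) Let $Y\to C$ be a morphism from a smooth projective variety onto a smooth curve, over an algebraically closed field. Let $V\subset Y$ be the complement of a divisor. Let $\sigma$ be a section whose general point lies on a very free curve of its fibre in $V$, and let $\Sigma$ be an effective divisor on $C$. Attaching such curves to $\sigma$ and smoothing, one obtains a section $\sigma'$ with
$$\sigma'|_\Sigma=\sigma|_\Sigma,\qquad H^1(C,\sigma'^*T_{Y/C}(-\Sigma))=0.$$
If $V=Y$, one can also prescribe $\sigma'$ in finitely many smooth fibres away from $\Sigma$. See \cite[II.7, IV.6]{Ko96}, \cite[\S2]{GHS} and \cite{HT}.

The deformations of $\sigma'$ realise all jets along $\Sigma$ in a Zariski neighbourhood of $\sigma|_\Sigma$. Suppose that $\Sigma$ contains $\sigma^{-1}(Y\setminus V)$ with large multiplicities. The attached curves miss $Y\setminus V$. So, by intersection numbers, a deformation stays in $V$ outside $\Sigma$ if its contact orders with $Y\setminus V$ along $\Sigma$ are those of $\sigma$.

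\subsection{A gluing lemma}

A \emph{complete field} will be a field $K$ complete for a nontrivial non-archimedean absolute value with countable value group. We use the Berkovich line $\PP^{1,\rm an}_K$ \cite{Be}. At a point $\xi$ of type $2$ or $3$, the local ring $\cO_\xi$ is a henselian valued field with completion $\cH(\xi)$. A point of type $3$ has a basis of neighbourhoods $\{r_1\le|P|\le r_2\}$ with $P$ an irreducible polynomial; we call them annuli.

The sections of a smooth quasi-projective scheme over an affinoid algebra form a Banach manifold. Its tangent spaces are the modules of sections of the relative tangent bundle. We use the implicit function theorem in the following form: an analytic map of Banach manifolds is open at each point where its differential is onto.

\begin{lem}\label{glue}
Let $Y\to\PP^1_K$ be projective, and let $V\subset Y$ be an open set with smooth generic fibre. Let $D_0,D_\infty$ be closed sets covering $\PP^{1,\rm an}_K$ and meeting in their common boundary, a finite set of points of type $3$. Let $\sigma_0,\sigma_\infty$ be analytic sections near $D_0,D_\infty$ which lie in $V$ outside a finite set $\Sigma\subset\PP^1(K)$. Suppose that at each boundary point $\xi$ they are joined by a very free curve of $V_{\cH(\xi)}$.

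Then there is an algebraic section which lies in $V$ outside $\Sigma$ and agrees with the given sections at $\Sigma$ to any prescribed order.
\end{lem}

\begin{proof}
Resolve the singularities of $Y$, and blow up the values of the sections over $\Sigma$ sufficiently often. Then remove three closed sets: the locus where the projection is not smooth; the closure of the locus over $\PP^1\setminus\Sigma$ which does not map to $V$; and all components over $\Sigma$ except the last exceptional divisors. The sections lie in what remains. So we may assume that $V$ is smooth over $\PP^1$ and that $\Sigma$ is empty.

By (V1), there is a family $\omega$ of very free curves joining $\sigma_0$ to $\sigma_\infty$ over a union $A$ of small annuli around the boundary points. For $*=0,\infty$, replace $D_*$ by the affinoid closure of $D_*\setminus A$, including the adjacent boundary circles of $A$, and put $A_*=A\cap D_*$. There is a unit $\zeta$ on $A$ with $|\zeta|<1$ on $A_0$ and $|\zeta|>1$ on $A_\infty$.

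Write $\omega(\lambda)$ for the value of $\omega$ at $\lambda\in\PP^1$. For functions $\epsilon_*$ on $A_*$, consider the equations
$$\omega'(\epsilon_0)=\sigma_0'\ \text{ on }A_0,\qquad \omega'(1/\epsilon_\infty)=\sigma_\infty'\ \text{ on }A_\infty,$$
with unknown sections $\omega',\sigma_0',\sigma_\infty'$ over $A,D_0,D_\infty$. We have a solution for $\epsilon_0=\epsilon_\infty=0$.

The linearised equations are surjective there. Indeed, by (V1) the variations of $\omega(0)$ and $\omega(\infty)$ can be prescribed independently on $A$. Moreover $D_*\cup A$ is affinoid, so each section of $\sigma_*^*T_{V/\PP^1}$ over $A_*$ is a difference of sections over $A$ and $D_*$.

The equations can therefore be solved for $\epsilon_0=\zeta^M$ and $\epsilon_\infty=\zeta^{-M}$ with $M$ large. The sections $\sigma_0'$, $\omega'(\zeta^M)$ and $\sigma_\infty'$ glue, and the result is algebraic by GAGA.
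\end{proof}

\subsection{Filling holes}

Call a field $K$ \emph{cyclic} if it contains all roots of unity and, for some $\pi\in K$, its finite extensions are exactly the fields $K_m=K(\pi^{1/m})$, with $[K_m:K]=m$. Let $X$ be smooth, projective and rationally connected over $K$. A point of $X$ over an extension $F$ is \emph{geometrically trivial} if it is $R$-equivalent over $\bar KF$ to a point of $X(\bar K)$. It is then equivalent to all of them.

By a \emph{domain} we mean a subset of $\PP^{1,\rm an}_K$ which is geometrically the complement of finitely many disjoint open discs with boundary points of type $3$.

\begin{lem}\label{holes}
Let $K$ be complete and cyclic, and let $\varphi$ be an analytic map from a neighbourhood of a domain $D$ to $X$. If $\varphi(\xi)$ is geometrically trivial at each boundary point $\xi$, then $\varphi(D(K))$ lies in one $R$-equivalence class.
\end{lem}

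\begin{proof}
Choose the coordinate $z$ so that the two points to be compared are $0$ and $\infty$. Choose $m$ such that $K_m$ contains a centre $c$ of each missing disc, and such that each $\varphi(\xi)$ is equivalent to $\varphi(0)$ over $K_m\cH(\xi)$.

The class of $c$ in $\varprojlim K_m^*/K_m^{*l}$ is $(\pi^{1/m})^{j(c)}$ with $j(c)\in\hat\ZZ$. Choose an integer $h$ with $j(c)\ne hm$ in $\ZZ_p$ for all $c$ and all primes $p\mid m$. For $l$ sufficiently divisible, the degree of $(c\pi^{-h})^{1/l}$ over $K_m$ is then divisible by each of these primes.

Put $z=\pi^hw^l$, and let $\xi'$ be a point of the $w$-line over a boundary point. In $K_m\cH(\xi')$ one of the ratios $z/c$ is a principal unit, so $c\pi^{-h}$ is an $l$-th power. Let $K_r$ be the algebraic closure of $K$ in $\cH(\xi')$. Then $\mathrm{lcm}(m,r)/m$ is divisible by every prime factor of $m$, which forces $m\mid r$.

So the pull-back of $\varphi$ is equivalent to $\varphi(0)$ over $\cH(\xi')$ itself. By (V2) and Lemma \ref{glue} we can glue it to this constant map, keeping its values at $w=0,\infty$.
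\end{proof}

\section{Rational curves in a degenerate fibre}\label{s3}

\subsection{Loops and trees}

Let $\cX\to S$ be a projective morphism of smooth varieties with rationally connected general fibre. Suppose that $S$ is affine and has \'etale coordinates which include $t_1,\dots,t_r$. We call the family \emph{monomial} if the following conditions hold.
\begin{itemize}
\item The divisor of $t_j$ on $\cX$ is $\sum_{i\in I_j}m_iE_i$, with $E_i$ smooth and the sets $I_j$ disjoint.
\item At each point of $\cX$ there are \'etale local coordinates $x_i,y_l$, where the $x_i$ define the $E_i$ through the point. Each $t_j$ vanishing there is $\prod x_i^{m_i}$, the product being over those $i$ in $I_j$. The other coordinates of $S$ are among the $y_l$.
\end{itemize}
It is \emph{semistable} if all $m_i$ are $1$. In this section the ground field is algebraically closed, and $N\ge1$ is a fixed integer.

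Put $I=\bigcup I_j$, and let $s_i$ be the canonical section of $\cO(E_i)$. For $J\subset I$, let $\cT_J$ be the variety of tuples $(p,(f_i)_{i\in I})$, where $p$ lies on $E_i$ exactly for $i\in J$, each $f_i$ is a nonzero vector of $\cO(E_i)_p$, and $f_i=s_i(p)$ for $i\notin J$. It is a $\mathbb G_m^J$-torsor over a stratum of $\cX$. Since $t_j$ trivialises $\cO(\sum_{I_j}m_iE_i)$, the product $\theta_j=\prod_{i\in I_j}f_i^{m_i}$ is a unit on $\cT_J$.

A \emph{loop} is a pair $\gamma=(p,a)$, with centre $p\in\cX$ and \emph{label} $a\in(\ZZ/N)^I$, such that $a_i=0$ if $p\notin E_i$. We put $l\gamma=(p,la)$. Let $\Omega$ be algebraically closed. A point of $\cT_J(\Omega((z)))$ whose image in $\cX$ extends to $\Omega[[z]]$ has a loop: the limit point, together with the orders of the $f_i$. A rational map from a smooth curve to $\cT_J$ thus has a loop wherever the map to $S$ is regular. The label is zero except possibly at the \emph{punctures}, where the map to $\cT_J$ is not regular.

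\begin{df}
A \emph{tree} is a nodal curve of genus zero with marked smooth points, together with a rational map from each component to some $\cT_J$, constant in $S$. We require opposite loops on the two branches of each node, and zero labels at the unmarked smooth points. The loops at the marked points are its \emph{legs}.

Two loops $\gamma,\gamma'$ are \emph{equivalent} if there is a tree with legs $\gamma,-\gamma'$. A loop is \emph{null} if it is equivalent to one with zero label.
\end{df}

Trees are a concrete form of the twisted maps of \cite{AV} to a root stack. Equivalence is reflexive (take $f_i=z^{a_i}$ over $p$) and transitive. Given a tree with two legs, pull back by $z\mapsto z^l$ each component of the chain between them, and copy the side branches. This shows that $\gamma\sim\gamma'$ implies $l\gamma\sim l\gamma'$. Taking $l\equiv-1$ gives symmetry. It also follows that multiples of null loops are null, so null legs can be removed by grafting trees onto them.

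The main result of this section is the following.

\begin{prop}\label{vanishing}
Let $p\in\cX$, and let $a\in\ZZ^I$ satisfy $a_i=0$ for $p\notin E_i$ and $\sum_{i\in I_j}m_ia_i=0$ for all $j$. Then $(p,a)$ is null.
\end{prop}

We begin with the behaviour of loops in a limit.

\begin{lem}\label{limit}
Let $\cC$ be a nodal curve over $\Omega[[\lambda]]$ with smooth generic fibre. Let $f$ be a rational map from that fibre to $\cT_J$ such that the induced map to $S$ is regular on $\cC$. After a base change and a modification of $\cC$, each component of the special fibre carries a rational map to some $\cT_{J'}$, with the following properties. The two loops at a node are opposite. The punctures of $f$ specialise, together with their loops, to distinct smooth points. All other labels are zero.
\end{lem}

\begin{proof}
By semistable reduction we may assume that $\cC\to\cX$ is a morphism and that the punctures extend to disjoint sections in the smooth locus. Divide $f_i$ by the power of $\lambda$ which makes it generically a unit along a given component, and restrict it. At a node $uv=\lambda^m$ we have $f_i=\text{unit}\cdot u^\alpha v^\beta\lambda^\delta$, so the two orders are $\alpha-\beta$ and $\beta-\alpha$. At a smooth point, the order is that of $f_i$ along the section through the point, or zero if there is none.
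\end{proof}

Thus equivalence of loops is preserved by specialisation. It is defined by countably many constructible conditions, so each class is a countable union of closed sets. It is unaffected by extending the algebraically closed ground field. \emph{For the rest of the section we may therefore work over $\CC$.}

\subsection{Loops in a family}

\begin{prop}\label{constant}
Let $T$ be an irreducible curve in a fibre of $\cX\to S$, and let $a$ be a label with $a_i=0$ unless $T\subset E_i$. Then the loops $(p,a)$, $p\in T$, are all equivalent.
\end{prop}

We prove a more general statement by induction. A \emph{null variety} is a smooth irreducible quasi-projective variety $V$, with a dense open set $U$ and a morphism $U\to\cT_J$, such that every arc $\mathrm{Spec}\,\Omega[[z]]\to V$ with generic point in $U$ has a null loop. One may shrink $U$ freely.

\begin{prop}\label{countable}
Let $B$ be a smooth projective curve with a local parameter $z$ at a point $b$. Let $V\to B$ be a dominant morphism from a null variety, with irreducible general fibre. Assume that each point of $U$ lies on a very free curve of its fibre, and that $U\to S$ factors through a rational map from $B$ which is regular at $b$. Then the loops of the formal sections $\mathrm{Spec}\,\CC((z))\to U$ fall into countably many classes.
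\end{prop}

This implies Proposition \ref{constant}. Let $J=\{i:T\subset E_i\}$, and represent $a_i$, $i\in J$, by positive integers. At a general point of $T$ consider the arc given by $x_i=z^{a_i}$ and $y_l$ constant. All these arcs lie over one branch of an algebraic curve in $S$. Let $V=U$ be the union of the fibres over that curve where no $t_j$ vanishes. We find countably many classes on $T$. Each is a countable union of closed sets, so one of them is all of $T$.

To prove Proposition \ref{countable}, choose a smooth compactification $\bar V\to B$ in which $V$ and $U$ are complements of divisors, and on which the map to $\cX$ is regular near the fibre over $b$. The loop of a formal section depends only on its centre and its contact orders with $\bar V\setminus U$. So if the proposition fails, there is an irreducible curve $T$ of jets at $b$, with constant contact orders, whose loops are not all equivalent. Each class then meets $T$ in a countable set. We call $T$ a \emph{moving family}.

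\begin{lem}\label{product}
Let $V$ be a null variety lying over one point of $S$, such that each point of $U$ lies on a very free curve of $V$. Then the loops of $U(\CC((z)))$ fall into countably many classes.
\end{lem}

\begin{proof}
Otherwise there is a moving family $T$. Take $\alpha\in U(\CC((z)))$ with jet in $T$, and $v\in U(\CC)$. By (V1) they are joined by a very free curve over some $\CC((z^{1/l}))$, $l\ge2$.

Let $K$ be a complete algebraically closed field in which $\CC$ is trivially valued. Choose $R>1$ outside $|K^*|$, and $\epsilon\in K^*$ with $|\epsilon|R^l<1$. On the disc $|w|\le R$ put $z=\epsilon w(w-1)^{l-1}$. At the boundary point $z$ is an $l$-th power, so Lemma \ref{glue} glues $\alpha(z)$ to the constant $v$. We obtain a rational curve which stays in $V$ outside $w=0,1$ and has the jet of $\alpha(z)$ at $0$.

By (V3) we can replace the jet of $\alpha$ by a general element of $T$, keeping the jet at $1$. All other loops of these curves are null. Hence the loops of general elements of $T$ are equivalent to a single loop, a contradiction.
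\end{proof}

Now let $U\to\cT_J$ be any irreducible variety lying over one point of $S$. For an open set $A\subset\PP^1$, a \emph{null family} is a dominant rational map $f:M\times A\dashrightarrow U$, with $M$ irreducible, whose geometric generic member has null loops at all points of $A$. It is \emph{complete} if $A=\PP^1$.

The functions which are constant on the general members of all complete null families form a subfield of $\CC(U)$. Let $Z$ be a smooth projective model of this field, and let $\rho:U\dashrightarrow Z$ be the induced map.

\begin{lem}\label{model}
Every null family $f$ lifts, after adding a parameter, to a dominant morphism $M'\times A\to V$, where $V$ is a null variety birational to $U\times\PP^1$. One can choose $V$ so that $\rho:V\to Z$ is a morphism whose general fibre is irreducible and contains a very free curve.
\end{lem}

\begin{proof}
The subfield defined by each complete family is algebraically closed in $\CC(U)$. So finitely many families suffice to define $Z$. Add to this list $f$ and the family of constant curves. On the generic member of each family choose a nonconstant function $y$ with a simple zero at each puncture in $A$, and multiply it by a new parameter. This lifts the family to a dominant family in $U\times\PP^1$.

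Let $U^0\subset U\times\PP^1$ be a smooth dense open set on which $\rho$ is regular. A point of $A$ at which a generic member leaves $U^0$ defines a valuation of $\CC(U^0)$. By Abhyankar's inequality it is a multiple of a divisorial valuation. A transversal arc at the generic point of that divisor has a null loop. At a puncture this holds because $y$ forces the multiple to be $1$; elsewhere the label is zero.

Take a normal crossings compactification of $U^0$ which contains these divisors and on which the maps to $\cX$ and $Z$ are regular. Let $V$ be the union of $U^0$ and the open strata of these divisors. Specialisations and multiples of null loops are null, so $V$ is a null variety. The general members of our families are morphisms to $V$.

Finally apply to $V$ the construction of the rational quotient by smoothing chains of free curves \cite[IV.4, IV.5]{Ko96}, which does not need properness. It gives a rational map contracting all rational curves through very general points, such that two general points of a general fibre lie on a rational curve of $V$. This map contracts our complete families. Conversely, every dominant family of rational curves of $V$ projects to a complete null family in $U$. So the quotient is $\rho$, and the last assertion follows.
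\end{proof}

\begin{lem}\label{bend}
For a null family $f$ with $A\subset\mathbb A^1$, the maps $\rho\circ f_m:A\to Z$ depend on at most $\dim Z$ parameters.
\end{lem}

\begin{proof}
By Lemma \ref{model} we may take $f:M\times A\to V$ to be a dominant morphism. Shrink $U^0$ so that its points lie in smooth irreducible fibres of $\rho$, on very free curves of these fibres.

Suppose the assertion false. We shall construct, over an extension of $\CC$, a rational curve with only null loops which is nonconstant in $Z$. It will pass through a point of $V$ that is generic over a countable field $k_0$ of definition of all the data. Spreading it out gives a complete null family not contracted by $\rho$, which is absurd.

\emph{Step 1: a family of discs.} Let $z_0$ be the coordinate on $A$. The Taylor coefficients of $\rho f_m$ at $z_0$ lie in $\CC(M\times A)$. By assumption they are not all algebraic over the field generated by $z_0$ and $\rho f_m(z_0)$. Choose a divisorial valuation, trivial on that field, at which one of them has a pole.

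Over the valuation ring, $\rho f_m$ does not extend to the point $z_0$ of the special fibre. After a finite extension, some component of the resulting tree of bubbles is nonconstant in $Z$ and passes through the generic point of $Z$. Choose its coordinate $z$ so that this happens at $z=0$ or $z=\infty$.

In geometric terms, we have a smooth variety $P$ with \'etale coordinates $(x,s)$, and a generically finite map $(m,z_0):P\setminus\{s=0\}\to M\times A$, where $z_0$ extends to $P\to A$. We also have a function $z_1\equiv z_0\bmod s$ and an integer $h>0$ with the following property. If
$$\Phi(x,s,z)=f_{m(x,s)}\bigl(z_1(x,s)+s^hz\bigr),$$
then $\rho\Phi$ restricts on $s=0$ to a family $\Gamma(x,z)$ of nonconstant rational curves, and $x\mapsto\Gamma(x,z)$ is dominant for general $z$. Centre the coordinates at a $k_0$-generic point of $\{s=0\}$.

\emph{Step 2: closing up in $Z$.} Let $K$ be as in Lemma \ref{product}, and fix $1<R_1<R_2$ in $|K^*|$. For $x$ and $s\ne0$ small, $\Phi$ maps the disc $|z|\le R_2$ into $V$. On the annulus $R_1\le|z|\le R_2$ consider the equation
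$$\rho\Phi(x_1(z),s,z)=\Gamma(x_2(z),z),$$
where $x_1$ is analytic on $|z|\le R_2$ and $x_2$ is analytic on $R_1\le|z|\le\infty$.

The annulus contains no point of $\PP^1(\CC)$. Hence $\rho\Phi$ is analytic there for small $(x,s)$, including $s=0$, and $\partial\Gamma/\partial x$ is surjective there. The linearisation at the solution $x_1=x_2=s=0$ is $(\partial\Gamma/\partial x)(\dot x_1-\dot x_2)$. It is onto by Laurent decomposition. So there are small solutions with $s\ne0$.

The two sides then define a nonconstant morphism $\Gamma':\PP^1_K\to Z$. On $|z|\le R_2$ it has the lift $\sigma_0(z)=\Phi(x_1(z),s,z)$ to $V$. For very general $z\in\CC$, the point $(x_1(z),s,z)$ reduces to a $k_0$-generic point of the divisor $s=0$ and does not lie on that divisor. Therefore $\sigma_0(z)$ is $k_0$-generic in $V$.

\emph{Step 3: closing up in $V$.} Lift $\Gamma$ to $U^0$ over a finite extension of its function field, defined over $k_0$. By Abhyankar's lemma, near $(x,z)=(0,\infty)$ this lift is given by Laurent series in $z^{-1/l}$ with coefficients in $\CC[[x]]$. Put $z=w^l$ and substitute $x=x_2(z)$. We obtain a lift $\sigma_\infty$ of $\Gamma'(w^l)$ to $U^0$ on $R_1\le|z|<\infty$, meromorphic at $\infty$.

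Take a point $\xi$ of type $3$ on the central segment of the annulus. The finite extensions of $\cH(\xi)$ are generated by roots of $w$. After replacing $l$ by a multiple, (V1) joins $\sigma_0(\xi)$ to $\sigma_\infty(\xi)$ by a very free curve in the fibre of $\rho$, and the label of $\sigma_\infty$ at $\infty$ is zero. Apply Lemma \ref{glue} to the pull-back of $V\to Z$ by $\Gamma'(w^l)$, keeping the jet at $\infty$ and one $k_0$-generic value of $\sigma_0$. This gives the required curve.
\end{proof}

\begin{proof}[Proof of Proposition \ref{countable}]
We use induction on the dimension $\nu$ of the image in $\cX$ of a general fibre of $U\to B$. We may assume $V\to B$ smooth. Suppose that $T$ is a moving family. After replacing $B$ by a cover which is \'etale at a point over $b$, we have a section $\sigma$ of $\bar V$ with jet in $T$.

Put $q=\dim\cX+1$, and fix distinct $c_1,\dots,c_q\in\CC$. Over $\overline{\CC(\lambda)}$ consider the cover of $B$ given by
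$$z=\prod_{i=1}^q(u-\lambda c_i).$$
It is \'etale at the $q$ points over $b$. Apply (V3) to the pull-back of $\sigma$, and put $\Omega=\overline{\CC(T^q)}$. Over a finite extension of $\Omega((\lambda))$ we obtain a section whose jets at these points form the generic point $(\tau_1,\dots,\tau_q)$ of $T^q$. Elsewhere it leaves $V$ only over a fixed finite subset of $B\setminus\{b\}$.

Let $\lambda$ tend to $0$, and apply Lemma \ref{limit} to a model containing the line with coordinate $u/\lambda$. This line acquires a rational map $f$ to some $\cT_{J'}$. The part of the limit attached at any finite point of the line is a tree. So the loop of $f$ at $c_i$ is equivalent to that of $\tau_i$, and its loops on $A=\mathbb A^1\setminus\{c_1,\dots,c_q\}$ are null.

Spread $f$ out, and let $Y\subset\cX$ be the closure of the union of the resulting curves. It lies over one point of $S$. It is contained in the fibre over $b$ of the closure of the image of $U$ in $\cX\times B$, so $\dim Y\le\nu$. Let $U'$ be the preimage of $Y$ in $\cT_{J'}$. Translating $f$ by the torus gives a null family $M\times A\dashrightarrow U'$, with $M$ dominating $T^q$.

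Apply Lemma \ref{model} to obtain $\rho:V'\to Z$, and keep the name $M$ for the enlarged parameter space. The orbits of $N$-th powers of cocharacters form complete null families. Hence $\rho$ factors through $Y$.

If $Z$ is a point, the loops at $c_1$ contradict Lemma \ref{product}. Otherwise a general fibre of $\rho$ has an image of dimension less than $\nu$ in $\cX$. By Lemma \ref{bend}, the maps $\rho f_m$ depend on fewer than $q$ parameters. So through a very general point of $M$ passes a curve along which $\rho f_m$ is constant and some $\tau_i$ is not. Pull $V'\to Z$ back by this map $\rho f_m$, over a suitable open subset of $\PP^1$. We obtain a null variety whose formal sections at $c_i$ have uncountably many classes. This contradicts the induction hypothesis.
\end{proof}

\subsection{Proof of Proposition \ref{vanishing}}

We may assume $a\ne0$. In coordinates at $p$, put $x_i=u^{c+a_i}v^c$ with $c$ large, and keep the $y_l$ constant. The coordinates of $S$ become functions of $uv$. This gives a smooth pointed curve $(B,b)\to S$, on which $\prod t_j$ vanishes only at $b$, and a smooth surface $Y\to\cX\times_SB$, which we may take projective over $B$. At a point $o\in Y$ the functions $u,v$ are coordinates, and $uv$ is a local parameter of $B$ at $b$. Let $Y\to B'$ be the Stein factorisation, and let $b'$ be the image of $o$.

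Consider stable maps to the fibres of $Y\times(\cX\times_SB)\to B'\times B$. By (V3), the graph of the geometric generic fibre of $Y$, with suitable rational curves attached, deforms to the graph of a map $g$ with $H^1(g^*T_{\cX/S})=0$. So this comb lies in a component of the moduli space which dominates $B'\times B$ and whose general point is a graph. Cover the component by a normal irreducible variety $M$, proper over $B'\times B$ and carrying a family $\cC$ of stable maps. Let $m_0\in M$ be a limit of the comb over $(b',b)$.

Near a node of a fibre $\cC_m$, the family has the form $u'v'=\epsilon$ with $\epsilon$ a nonzero function on $M$. Take $m'$ near $m$, not over $b$, with $\epsilon(m')\ne0$. Local equations of the $E_i$ have winding numbers along the vanishing cycle of $\cC_{m'}$. These do not depend on $m'$, because $M$ is normal. Together with the image of the node they form a loop, defined up to sign, whose label is locally constant as the node moves. It is the loop given by Lemma \ref{limit} along any arc through $m$ whose generic point is general.

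Let $m$ lie over $b'$. The part of $\cC_m$ over $o$ is a node, or a tree of rational curves linking the two branches at $o$. By Lemma \ref{limit}, the loops at the nodes separating these branches are either all null or all non-null. Call $m$ \emph{good} in the first case. Points not over $b$ are good.

Along an irreducible curve in $M_{b'}$, a separating node of the generic member specialises to separating nodes, all with the same label. If the curve does not lie over $b$, this label is zero. If it does, Proposition \ref{constant} applies. Hence goodness is constant on the connected components of $M_{b'}$.

The Stein factorisation of $M\to B'\times B$ is an irreducible surface, finite over $B'\times B$. Its fibre over $b'$ has pure dimension one. So every connected component of $M_{b'}$ maps onto $B$, and $m_0$ is good. At $m_0$, the node at the end of the branch $v=0$ has loop $\pm(p,a)$. \qed

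\section{Lifting $R$-equivalence}\label{s4}

\subsection{Models}

Let $K$ be a complete field with residue field $k$ and divisible value group. Let $X$ be a smooth projective rationally connected $K$-variety. A \emph{model} of $X$ is the pull-back to $\cO_K$ of a monomial family, where all $t_j$ map to nonzero elements of the maximal ideal. We also allow the pull-back of a regular strict normal crossings model over a power series ring with algebraically closed residue field; it has the same local form. We need three properties.

\medskip\noindent
(M1) \emph{Some smooth projective modification of $X$ has a semistable model.}

Embed $k$ in $K$, and define $X$ over a subfield $k(S)$ with $S$ projective. By \cite[Thm.~1.1]{ADK}, the family becomes a morphism of strict toroidal embeddings after projective modifications of the source and the base. By \cite[Thm.~2.7]{ALT}, it then becomes semistable after a projective subdivision of the source and a toroidal alteration of the base. Near the centre of the valuation this alteration is given by a dominant monomial map. Since $K^*/k^*$ is divisible, the $K$-point of $S$ lifts to it once the coordinates have been multiplied by suitable elements of $k^*$.

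A birational morphism of smooth projective varieties is surjective on points over every field. So the modification will be harmless.

\medskip\noindent
(M2) Let $p$ be a $k$-point of the special fibre. Its \emph{tube}, the set of points reducing to $p$, is given by
$$|x_i|<1,\qquad |y_l|<1,\qquad \prod_{i\in I_j,\ p\in E_i}x_i^{m_i}=t_j,$$
where the $y_l$ are now the remaining coordinates along the fibre. Suppose that the exponents in each equation are coprime. The equations then define a torsor under a split torus $G$.

\emph{Let $F$ be a complete extension of $K$. Two $F$-points of the tube whose ratio in $G(F)$ is an $N$-th power are linked by a chain of analytic maps $z\mapsto\psi(z^N)$, where $\psi$ maps an open disc or annulus centred at $0$ to the tube.}

For the $y_l$, use $y+(y'-y)z^N$. For the $x_i$, the inequalities define a convex open set of valuation vectors, and the value group is dense. So one can pass from $x$ to $x'$ inside the tube by small steps $x\mapsto x\chi(z)^N$, with $\chi$ in a basis of cocharacters.

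\medskip\noindent
(M3) Let $c_i\in K^*$ satisfy $|c_i|<1$ for $i\in J$ and $c_i=1$ otherwise. Suppose that each $t_j/\prod_{I_j}c_i^{m_i}$ is a unit. Let $f:\PP^1_k\dashrightarrow\cT_J$ map to the special fibre, with $\theta_j\circ f$ equal to the residue of this unit for each $j$.

\emph{Then there is an analytic map $\varphi$ from a connected neighbourhood of the Gauss point $\eta$ to $X$, with the following property. Let $z$ be a coordinate vanishing at a $k$-point of $\PP^1$, where $f$ has centre $p$ and $f_i$ has order $a_i$. On some annulus $r<|z|<1$, the map $\varphi$ takes values in the tube of $p$, and $x_i\circ\varphi$ is a constant times $z^{a_i}$ times a principal unit.}

Indeed, consider the equations $s_i=c_if_i$ and $\prod_{I_j}f_i^{m_i}=t_j/\prod_{I_j}c_i^{m_i}$, in a point of the model and nonzero vectors $f_i$. The local form shows that they define a smooth $\cO_K$-scheme. By Hensel's lemma $f$ lifts to the valuation ring of $\cO_\eta$. The description on the annuli is read off from the reductions of the coordinates.

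\subsection{Analytic curves of genus zero}

\begin{prop}\label{typethree}
Suppose that $K$ is algebraically closed, and let $F=\cH(\xi)$ with $\xi$ of type $3$. Then every point of $X(F)$ is $R$-equivalent to a point of $X(K)$.
\end{prop}

\begin{proof}
Take a semistable model. By (V1), some quasi-finite subscheme of $W$ maps onto $X\times X$. So there is a $\delta$ such that, over any field, two points of $X$ become $R$-equivalent in an extension of degree at most $\delta$. Put $N=\delta!$.

The field $F$ is cyclic, with residue field $k$ and value group $|K^*|\times|\pi|^{\ZZ}$. So all points of $X(F)$ become equivalent over its extension of degree $N$. The same holds for type $3$ fields over algebraically closed complete extensions of $K$. Therefore:
\begin{itemize}
\item[$(*)$] at a boundary point of a domain, a map pulled back by a cover of geometric local degree $N$ is geometrically trivial.
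\end{itemize}

Let $\deg:F^*\to\ZZ$ be the exponent of $|\pi|$. To $\alpha\in X(F)$ attach the loop $(p,(\deg x_i(\alpha)))$, where $p$ is its reduction. Inverting $\pi$ changes the sign of this loop. By (M2), $(*)$ and Lemma \ref{holes}, points with the same loop are $R$-equivalent.

The loop of $\alpha$ is null by Proposition \ref{vanishing}. If its label is zero, compare $\alpha$ with a $K$-point of the tube. Otherwise the loop is the only leg of a tree. We use induction on the number of its components, for all algebraically closed complete extensions of $K$ at once.

Let $f$ be the map on the component carrying the leg, which we place at $z=\infty$. The divisor of $\theta_j$ has degree zero on every component. Starting from the ends of the tree, we see that all its orders are divisible by $N$. Hence $\theta_j\circ f$ is an $N$-th power. Dividing one $f_i$, with $i\in I_j\cap J$, by it, we obtain $\theta_j\circ f=1$ without changing any loop. Let $\varphi$ be given by (M3).

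In the annulus at $\infty$ choose $z_1\in F$ of degree $-1$. Then $\varphi(z_1)$ has the loop of $\alpha$. Choose also a $K$-point $z_0$ where $\varphi$ is defined. Take a domain over $F$ which contains both points and whose boundary lies in the annuli of (M3).

At the boundary points other than the one towards $\infty$, the loops have zero label or are, up to sign, legs of smaller trees. So $\varphi$ is geometrically trivial there, by induction and (V2). Substitute $z=z_0+(z_1-z_0)w^N$. By $(*)$, the remaining boundary point becomes geometrically trivial too. Lemma \ref{holes} now shows that $\varphi(z_1)$ is $R$-equivalent to $\varphi(z_0)\in X(K)$.
\end{proof}

\begin{prop}\label{lift}
Suppose that $K$ is cyclic.
\begin{itemize}
\item[(i)] An analytic map from a connected open subset of $\PP^{1,\rm an}_K$ to $X$ sends all $K$-points into one $R$-equivalence class.
\item[(ii)] The $K$-points of a tube as in (M2) lie in one class.
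\item[(iii)] For a semistable model, two points of $X(K)$ are $R$-equivalent if their reductions are $R$-equivalent in the special fibre.
\end{itemize}
\end{prop}

\begin{proof}
Any two $K$-points of the open set lie in a domain contained in it. So (i) follows from Lemma \ref{holes} and from Proposition \ref{typethree} over the completion of $\bar K$. Part (ii) follows from (i) and (M2) with $N=1$.

For (iii), take a $k$-morphism $g$ from $\PP^1$ to the special fibre. Lift it to a rational map to $\cT_J$ with all $\theta_j=1$. By (M3) and (i), some $K$-points in the tubes of $g(0)$ and $g(\infty)$ are equivalent. Conclude by (ii).
\end{proof}

\section{Proof of the theorems}\label{s5}

Call a projective $k$-scheme \emph{$R$-connected} if it has exactly one $R$-equivalence class. Say that $k$ has property (P) if every smooth projective rationally connected $k$-variety is $R$-connected.

\subsection{Laurent series}

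\begin{prop}\label{laurent}
A henselian discretely valued field $K$ with algebraically closed residue field $k$ of characteristic zero has property (P).
\end{prop}

\begin{proof}
Rational points exist by \cite{GHS} and \cite[7.5]{CT}. By (V2) we may take $K=k((t))$. Let $x,y\in X(K)$, and let $\sum m_iE_i$ be the special fibre of a regular strict normal crossings model. Let $N\ge2$ be a multiple of all $m_i$, and let $\gamma_x,\gamma_y$ be the loops of the two sections.

\emph{Step 1: a tree with three legs, two of which are $\gamma_x$ and $-\gamma_y$.} The existence of such a tree depends only on a finite truncation of the model and its divisors. By approximation \cite{Gr} we may therefore assume, for this step, that the model comes from a smooth projective variety $\cX$ over a curve $B$. We may also assume that $t$ is a local parameter at $b\in B$, and that $x,y$ are sections.

Consider the flat family of covers $C_{\lambda,\mu}\subset B\times\PP^1$ of $B$ given by
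$$(u-\mu)\,t=u(u-\lambda)^{N-1}.$$
Mark the points $P_1=(b,0)$ and $P_2=(b,\lambda)$. For general $\lambda$, the curve $C_{\lambda,0}$ is the union of a copy of $B$ through $P_1$ and a cover of $B$ through $P_2$. They meet along the reduced divisor $t=(-\lambda)^{N-1}$, over which the fibres of $\cX$ are smooth.

By (V3) we can modify $x$ and $y$, keeping their values at $b$, so that they agree along this divisor. They then define a map $g$ from $C_{\lambda,0}$ to the smooth locus of $\cX\to B$. Applying (V3) again with $\Sigma$ large, we get $H^1(g^*T_{\cX/B}(-P_1-P_2))=0$. So $g$ deforms to general $(\lambda,\mu)$ with its values at $P_1,P_2$ fixed. Its loops there are $\gamma_x$ and $(N-1)\gamma_y=-\gamma_y$.

Fix a general $\mu$, and let $\lambda$ tend to $0$. The points $P_1,P_2$ collide at the smooth point $(b,0)$ of $C_{0,\mu}$. Lemma \ref{limit} gives the tree over this point.

\emph{Step 2: equivalence over a larger field.} Let $L$ be the completion of $\bigcup_mk((s))((\tau^{1/m}))$ for the $\tau$-adic valuation. It is cyclic, with residue field $k((s))$ and value group $\QQ$. Embed $K$ in $L$ by $t=s\tau$.

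Take a component of the chain between our two legs, entered at $z=0$ and left at $z=\infty$. Counting orders of $\theta=\prod f_i^{m_i}$ on the tree, we see that on this component they are $1$ at $0$, $-1$ at $\infty$, and $0$ elsewhere, modulo $N$. So the multiplicities $m_i$ at the centres of the two loops are coprime, and $\theta=zh(z)^N$ for a rational function $h$.

Substitute $z=sw^N$, and divide one $f_i$, with $i\in J$, by $(wh)^{N/m_i}$. Then $\theta=s$, and (M3) applies over $L$ with the $c_i$ powers of $\tau$. By Proposition \ref{lift}(i) and (ii), the $L$-points of the tubes at the two ends all lie in one class. Following the chain, we find that $x$ and $y$ are $R$-equivalent over $L$.

\emph{Step 3: descent.} By (V2), some component $W'$ of the smooth $K$-scheme of very free curves joining $x$ to $y$ has an $L$-point. Take a regular strict normal crossings model of a smooth compactification of $W'$. The field $L$ has a valuation of rank two, with residue field $k$, for which the value of $t$ is divisible by no prime. So at the centre of our point the model has an equation $\prod x_i^{n_i}=t$ with coprime $n_i$.

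Choose integer vectors $(b_i)$ and $(c_i)$ with $\sum n_ib_i=1$ and $\sum n_ic_i=0$, such that all $b_i+\vartheta c_i$ are positive for some irrational $\vartheta$. Let $\xi$ be the point $|w|=|t|^\vartheta$ of $\PP^{1,\rm an}_K$. Setting $x_i=t^{b_i}w^{c_i}$ gives an $\cH(\xi)$-point of the compactification. Such points are then Zariski dense, so $W'(\cH(\xi))\ne\emptyset$. Lemma \ref{glue} glues the constant maps $x$ and $y$ at $\xi$, keeping the values at $0$ and $\infty$.
\end{proof}

\subsection{A lemma about degenerate fibres}

A normal variety is of \emph{klt type} if it carries a klt pair. Call a morphism $f:Y\to Z$ of quasi-projective $k$-varieties \emph{admissible} if it is projective and surjective, both varieties are of klt type, and the generic fibre is geometrically integral and rationally connected. Birational morphisms are allowed. Hogadi and Xu \cite[Thm.~1.2]{HX} prove that the fibre over every point $z\in Z$ contains a geometrically integral rationally connected $k(z)$-subvariety.

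\begin{lem}\label{fibres}
If $k$ has property (P), the fibres of an admissible morphism over $k$-points are $R$-connected.
\end{lem}

\begin{proof}
By Hogadi--Xu and (P), admissible morphisms are surjective on $k$-points. Given $g:\PP^1_k\to Z$, Hogadi--Xu also provides a smooth projective variety mapping to $Y\times_Z\PP^1$, with rationally connected generic fibre over $\PP^1$. It is rationally connected by \cite{GHS}, hence $R$-connected, and it has $k$-points over $0$ and $\infty$. We deduce:
\begin{itemize}
\item[$(**)$] if a projective closed subset $Z_0\subset Z$ and the fibres over its $k$-points are $R$-connected, then so is $f^{-1}(Z_0)$.
\end{itemize}

We use induction on $\dim Y$. If $Z$ is a point, apply (P) to a resolution. Otherwise, let $z\in Z(k)$, and extract a Koll\'ar component over it (\cite[Lemma~1]{Xu14}; this construction and the results of \cite{BCHM} hold over $k$). After shrinking $Z$, we get a projective birational morphism $Z_1\to Z$ and a plt pair $(Z_1,E+D_1)$. The divisor $E$ is the reduced fibre over $z$; it is $\QQ$-Cartier, geometrically integral and log Fano.

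We may replace $Y$ by a log resolution dominating $Z_1$, on which all $k$-irreducible boundary components are smooth. Let $\Delta$ be the reduced fibre $Y_z$. If $f$ is birational, add to $\Delta$ the strict transform of $D_1$, and the remaining exceptional divisors over $Z_1$ with coefficients close to $1$.

Run a $(K_Y+\Delta)$-minimal model program with scaling over $Z_1$. Subtracting a small multiple of the pull-back of $E$ makes the pair klt, so the program terminates \cite{BCHM}. Its end has one of two forms.
\begin{itemize}
\item If $f$ is birational, the end is a small modification of $Z_1$. Its fibre over $z$ is of klt type and birational to $E$. It is rationally connected by \cite{Zh}, hence $R$-connected.
\item Otherwise the end is a Mori fibre space. The fibre of its base over $z$ is $R$-connected by induction.
\end{itemize}

Let $Y_i\to Y'$ be an extremal contraction of the program, possibly the final one. It is admissible, by \cite{Zh} and \cite[Thm.~0.2]{Am}. Let $F$ be a positive-dimensional fibre over a $k$-point of $Y'_z$. The fibre $(Y_i)_z$ is the support of the pull-back of $E$, which is trivial on the ray. So one of its components $D$ meets $F$ and is non-positive on the ray. Since $F$ is connected, $F\subset D$.

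By dlt adjunction $D$ is normal, of klt type, and log Fano over $Y'$. The morphism from $D$ to its Stein factorisation is admissible, again by \cite{Zh,Am}. By induction $F$ is $R$-connected.

We can now go backwards through the program. If $Y'_z$ is $R$-connected, so is $(Y_i)_z$, by $(**)$. For a flip, $Y_{i+1}\to Y'$ is surjective on $k$-points, so $Y'_z$ is $R$-connected whenever $(Y_{i+1})_z$ is. Hence $Y_z$ is $R$-connected.
\end{proof}

\subsection{Valuations of higher rank}

\begin{prop}\label{transfer}
Let $K$ be a henselian valued field with divisible value group. If its residue field $k$ is cyclic and has property (P), then so does $K$.
\end{prop}

\begin{proof}
The fields $K$ and $k$ have the same Galois group, and $K$ is cyclic. Embed $k$ in $K$. A variety with two given points is defined over a finitely generated extension of $k$. The algebraic closure of that extension in $K$ is henselian, with residue field $k$ and divisible value group of finite rational rank. We may replace $K$ by it.

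Decomposing the valuation and using induction on its rank, we reduce to rank one. By (V2) we may assume that $K$ is complete. Take a semistable model (M1). Its special fibre is a fibre, over a $k$-point, of an admissible morphism between smooth $k$-varieties. It is $R$-connected by Lemma \ref{fibres}. Tubes of $k$-points contain $K$-points, so Proposition \ref{lift}(iii) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{higher}]
Divide the value group by its convex subgroup $\ZZ$. The resulting valuation is henselian and has divisible value group. Its residue field is henselian and discretely valued, with algebraically closed residue field, so it is cyclic. Apply Propositions \ref{laurent} and \ref{transfer}.
\end{proof}

\subsection{The uniform bound}\label{bound}

\begin{proof}[Proof of Theorem \ref{main}]
Smooth geometrically integral subvarieties of $\PP^n$ of degree at most $d$ are parametrised by a scheme of finite type over $\ZZ$. Those with a geometric very free curve of degree at most $j$ form an open subset, increasing with $j$. These subsets stabilise. So our varieties are the fibres of one smooth family with separably rationally connected fibres, over a scheme of finite type over $\ZZ$.

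Suppose that (i) fails for every $e$. Choose a counterexample $(K_e,X_e,x_e,y_e)$ for each $e$, and form a nonprincipal ultraproduct $(K,X,x,y)$. The field $K$ is henselian of residue characteristic zero, and its value group is a $\ZZ$-group. The variety $X$ is a fibre of our family.

Theorem \ref{higher} applies to the maximal unramified extension of $K$. By (V2), the points $x$ and $y$ are joined by a very free curve of some degree $e_1$, over an unramified extension of some degree $e_2$. For fixed $e_1,e_2$ this is a first-order condition. By \L o\'s's theorem it holds for some $e\ge e_1,e_2$, a contradiction. This proves (i).

If the residue fields of the $K_e$ are separably closed, that of $K$ is algebraically closed. The same argument then shows that rational points exist, after increasing $e$. Together with (i), this gives exactly one $R$-equivalence class, over the given field and over all its finite extensions.

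For $A_0$ we argue as in \cite{Pi}. Fix $x_0\in X(K)$. A closed point $P$ defines a $K(P)$-point which is $R$-equivalent to $x_0$. Pushing forward shows that $P$ is rationally equivalent to $[K(P):K]\,x_0$.
\end{proof}

\section{Proof of the corollary}\label{s6}

In characteristic zero, smooth Fano varieties of dimension $n$ are rationally connected and form a bounded family \cite[V.2]{Ko96}. A fixed multiple of the anticanonical class embeds them, over the ground field, with bounded degree in a fixed projective space. Theorem \ref{main} applies, with degrees measured in this embedding.

Smooth complete intersections in $\PP^n$ with $\sum d_i\le n$ are parametrised by a scheme of finite type over $\ZZ$. Those which are not separably rationally connected form a closed subset with no point of characteristic zero. This subset lies over finitely many primes. Take $e$ larger than these primes and apply Theorem \ref{main}. \qed

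\begin{rem}
The condition $\sum d_i\le n$ cannot be weakened. If $\sum d_i\ge n+1$, a smooth complex complete intersection $Y$ of positive dimension is not uniruled. Chains of rational curves specialise, so two very general points of $Y(\CC)$ are not $R$-equivalent over $\CC((t))$.
\end{rem}

\end{document}
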